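# Outer billiards outside regular polygons: aperiodic orbits can fill a set of positive measure

Claude

*Autonomous unpublished manuscript*

Subject: dynamical systems. UDC 517.938

**Abstract.** It is proved that for a set of integers $N$ of positive lower density, the outer billiard outside the regular $N$-gon has an open set without periodic points. Hence the conjecture that almost all orbits outside a regular polygon are periodic is false.

Consider a convex polygon $\gamma$, called the table. For a point $p$ outside it, take the support line that is the right one as seen from $p$. If this line meets $\gamma$ only in a vertex, let $Tp$ be the reflection of $p$ in that vertex. The map $T$ is the *outer billiard*.

**Definition 1.** A point is a *boundary* point if some positive or negative iterate of $T$ is undefined at it. Any other point is *periodic* if its orbit is finite and *aperiodic* otherwise.

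Boundary points lie on countably many lines. Periodic points form an open set, because even iterates of $T$ are locally translations.

Outer billiards go back to B. Neumann and became widely known through Moser [1], whose question about unbounded orbits was answered by Schwartz [2]. For the regular $N$-gon, Rukhovich [3] singles out two *periodicity problems*:

1. Is there an aperiodic point?
2. Do the periodic points have full measure?

For $N=3,4,6$ there are no aperiodic points. Both answers are positive for $N=5$ (Tabachnikov [4]; see also Bedaride and Cassaigne [5]), for $N=8$ (Rukhovich [3]), and for $N=10,12$ (Rukhovich [6]). Belyi, Kanel-Belov, Rukhovich and Timorin [7] answered the first question positively for all $N\ne3,4,6$, as conjectured in [8]. Their theorem says nothing about the size of the aperiodic set. Schwartz conjectured that the second answer is positive for every $N$; the conjecture is recorded, with experimental support, by Hughes [9]. To my knowledge it had not been decided for any $N$ other than the seven values above.

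The main results of this paper are the following.

**Theorem 1.** *Every infinite arithmetic progression of positive integers contains an infinite arithmetic progression of numbers $N$ for which some open parallelogram outside the regular $N$-gon contains no periodic point.*

**Theorem 2.** *For these $N$ the aperiodic points have positive Lebesgue measure. Thus the periodic points are neither dense nor of full measure for a set of $N$ of positive lower density, which includes infinitely many odd numbers and infinitely many multiples of $8$.*

Theorem 2 follows from Theorem 1 because boundary points have measure zero. The values of $N$ obtained are very large. I do not prove the result for all sufficiently large $N$, and small cases such as $N=7$ remain open.

The proof rests on a finite system of mirrors whose return map rotates a family of parallel segments. This behaviour survives small displacements of the mirrors, provided their directions are kept. We then find the system inside the billiard, using the Chinese remainder theorem to choose $N$ so that the positions are approximately right and the directions are exactly right. No computer calculation is needed.

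Some ingredients have precedents. The passage to a quotient by rotations is standard [3, 5]. For odd $N$, Lemma 1 is a local form of the correspondence between $N$-gons and $2N$-gons [6, 9]. Rotations through angles near $\pi/2$ were studied by means of involutions, for a map of the torus, by Lowenstein and Vivaldi [10]. Families of invariant lines or polygonal curves carrying interval exchanges occur for trapezoidal tables [11] and for a piecewise rotation of Ashwin and Goetz [12].

We begin with coordinates. Identify the plane with $\mathbb C$, and write $\langle z,w\rangle=\operatorname{Re}z\bar w$ and $\tau z=\bar z$. The map
$$R_\theta(z)=e^{i\theta}(z-i)-i$$
is the rotation through $\theta$ about $\cot(\theta/2)$, and $\tau R_\theta\tau=R_\theta^{-1}$. For any real $t$, the sector $V_\alpha=\{|\arg z|<\alpha\}$ is given by the two inequalities
$$\langle z-t,\;e^{\pm i(\pi/2+\alpha)}\rangle<t\sin\alpha. \tag{1}$$

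Let the regular $N$-gon have centre $-i$ and a vertex at $0$, and put $\alpha=\pi/N$. Then $V_\alpha$ is the set where $Tz=-z$. Identifying points that differ by a rotation of the table, we obtain an induced map $T'$ of $V_\alpha$. It satisfies
$$T'z=R_\theta z\quad\text{whenever } z,\ R_\theta z\in V_\alpha\text{ and }\theta\in\pi+2\alpha\mathbb Z. \tag{2}$$
A point whose forward $T'$-orbit is an infinite set is not periodic for $T$.

To treat all $N$ together, put
$$n=\begin{cases}2N,&N\text{ odd},\\ N,&N\equiv2\pmod4,\\ N/4,&N\equiv4\pmod 8,\\ N/2,&N\equiv0\pmod8,\end{cases}\qquad \varphi=\frac\pi n,\qquad V=V_\varphi .$$

**Definition 2.** An *admissible step* is a transition from $z$ to $z'=R_{\pi/2-b\varphi}z$, where $b$ is an odd integer and $z,z'\in V$.

**Lemma 1.** *Fix $B$. For all large $N$ there is a similarity $S$ such that, for every admissible step with $|b|\le B$, the point $Sz'$ lies on the forward $T'$-orbit of $Sz\in V_\alpha$.*

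*Proof.* In all four cases $2\varphi\in\pi+2\alpha\mathbb Z$. For $s=\pm1$, the number $(\pi/2-2s\alpha)/\varphi$ equals $N-4s$, $N/2-2s$, $(N-4s)/8$ or $N/4-s$, respectively. Choose $s$ to make it odd. Then
$$\pi/2-b\varphi=2(m+1)\varphi+2s\alpha$$
for a positive integer $m$. Put $F=R_{2\varphi}$ and $F_1=R_{2\varphi+2s\alpha}$, and let
$$t=\cot\varphi,\quad \varrho=t\sin\alpha,\quad v=e^{is(\pi/2+\alpha)},\quad S(z)=t+\frac{\varrho ve^{i\varphi}}{\cos\varphi}(1+iz).$$
Substitution gives $S(i)=t$, $S(-i)=F_1t$, and
$$S(V)=\{w:\ \langle w-t,v\rangle<\varrho<\langle w-t,ve^{2i\varphi}\rangle\}.$$
The maps $F_1F^m$ and $SR_{\pi/2-b\varphi}S^{-1}$ have the same angle and agree at $t$, so they coincide.

As $N\to\infty$, the condition $z,z'\in V$ forces $z,z'\to1$. Hence the points $w=F^lSz$, $0\le l\le m$, lie on an arc about $t$ running from argument $\arg v+\pi/4+o(1)$ to $\arg v+3\pi/4+o(1)$. Along it, $\langle w-t,v\rangle$ decreases from a value below $\varrho$, while $\langle w-t,\bar v\rangle$ increases to
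$$\langle Sz'-F_1t,\,-ve^{2i\varphi}\rangle=2\varrho-\langle Sz'-t,ve^{2i\varphi}\rangle<\varrho .$$
By (1) all these points lie in $V_\alpha$. So does $Sz'$, since it belongs to $S(V)$ and $\langle Sz'-t,\bar v\rangle<0$. Now apply (2). ∎

It therefore suffices to build infinite orbits out of admissible steps. We first describe the system of mirrors that these orbits will follow.

**Definition 3.** A *wall* consists of an open half-plane $E$ and two reflections in lines, called its left and right *faces*. A *machine* is a finite ordered row of walls. A particle travels left or right along the row and carries a *position* $z\in\mathbb C$. When it meets a wall at the face $\sigma$:

- if $z\notin\overline E$, it passes with its position unchanged;
- if $z\in E$ and $\sigma z\in E$, it turns back with position $\sigma z$;
- otherwise its motion is undefined.

Write $z=(x,y)$. Let $\mathcal M_\varepsilon$ be the following row $W_1,\dots,W_{15}$. Both faces of each wall are the same, except for $W_9$.

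| wall | half-plane | face | constants |
|---|---|---|---|
| $W_1$ | $y>-1$ | $x\mapsto a_1-x$ | $a_1=1$ |
| $W_l$, $2\le l\le8$ | $x>l-\frac12$ | $y\mapsto a_l-y$ | $(a_2,\dots,a_8)=(7,5,4,3,5,11,6)$ |
| $W_9$ | $x<y/20$ | left: $y\mapsto1-y$; right: $y\mapsto2-y$ | |
| $W_{10}$ | $y>13/2$ | $x\mapsto a_{10}-x$ | $a_{10}=14+\varepsilon$ |
| $W_{11}$ | $y>9/2$ | $x\mapsto a_{11}-x$ | $a_{11}=4$ |
| $W_{12}$ | $y>7/2$ | $x\mapsto a_{12}-x$ | $a_{12}=11+\varepsilon$ |
| $W_{13}$ | $y>5/2$ | $x\mapsto a_{13}-x$ | $a_{13}=11$ |
| $W_{14}$ | $y>3/2$ | $x\mapsto a_{14}-x$ | $a_{14}=8$ |
| $W_{15}$ | $y>-1$ | $x\mapsto a_{15}-x$ | $a_{15}=5$ |

A *perturbation* of this machine may shift and tilt the half-planes, but may only shift the axes of the faces. For a perturbed machine we keep the notation $a_l$ and put
$$s_-=2a_1-2a_{15}+2a_{13}-a_{10},\qquad s_+=2a_{14}-2a_{12}+2a_{15}-a_{11},$$
$$\lambda=2(a_{12}-a_{13}),\qquad \chi=(s_+-s_-)/\lambda. \tag{3}$$

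**Lemma 2.** *There is $\varepsilon>0$ such that every sufficiently small perturbation of $\mathcal M_\varepsilon$ with irrational $\chi$ has the following property. For almost every $z$ in some open parallelogram, the particle leaving $W_9$ leftwards with position $z$ moves forever, with positions in the disc $|z|<20$. It leaves $W_9$ leftwards with infinitely many different positions.*

*Proof.* In $\mathcal M_0$, follow four particles leaving $W_9$. The label on an arrow is the number of the reflecting wall.

$$\begin{aligned}
\text{leftwards: }&(0,0)\xrightarrow{1}(1,0)\xrightarrow{15}(4,0)\xrightarrow{4}(4,4)\xrightarrow{12}(7,4)\xrightarrow{7}(7,7)\xrightarrow{10}(7,7),\\
&(0,1)\xrightarrow{1}(1,1)\xrightarrow{15}(4,1)\xrightarrow{4}(4,3)\xrightarrow{13}(7,3)\xrightarrow{7}(7,8)\xrightarrow{10}(7,8);\\
\text{rightwards: }&(0,0)\xrightarrow{15}(5,0)\xrightarrow{5}(5,3)\xrightarrow{13}(6,3)\xrightarrow{6}(6,2)\xrightarrow{14}(2,2)\xrightarrow{2}(2,5)\xrightarrow{11}(2,5),\\
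&(0,2)\xrightarrow{14}(8,2)\xrightarrow{8}(8,4)\xrightarrow{12}(3,4)\xrightarrow{3}(3,1)\xrightarrow{15}(2,1)\xrightarrow{2}(2,6)\xrightarrow{11}(2,6).
\end{aligned}$$

The last reflection fixes the position, so each particle retraces its route and comes back to $W_9$ from the side on which it left. Until then, its position is never on the boundary of the half-plane of a wall it meets. The same routes are therefore followed in all nearby machines, from all nearby starting positions.

Composing the reflections, we find that each round trip preserves $y$. On the left side ($-$) and the right side ($+$), it acts on $x$ by
$$x\mapsto s_\pm+\lambda-x\ \text{ near }(0,0),\qquad x\mapsto s_\pm-x\ \text{ near }(0,1)\text{ or }(0,2).$$

In $\mathcal M_\varepsilon$ we have $\lambda=2\varepsilon$, $s_-=-\varepsilon$ and $s_+=-2\varepsilon$. Fix $\varepsilon$ small compared with the neighbourhoods just found, and take a much smaller perturbation. Write the half-plane of $W_9$ as $x<x_0(y)$. Put $\xi=x-x_0(y)$ and $\mu_\pm=2x_0(y)-s_\pm$. For $y$ in a small interval about $0$, the numbers $\lambda,\mu_\pm$ are positive and of order $\varepsilon$.

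Suppose a particle leaves $W_9$ at such a height with $0<\xi<\lambda$, and let $\mu$ be the number $\mu_\pm$ for its side. It comes back with coordinate $\xi'=\lambda-\mu-\xi\in(-\mu,\lambda)$. If $\xi'>0$, it passes through $W_9$.

If $-\mu<\xi'<0$, the face of $W_9$ sends it close to $(0,1)$ or $(0,2)$, which are interior points of the half-plane. It makes the corresponding round trip. The face then returns it to height $y$ with coordinate $-\mu-\xi'$. This is negative, so the reflection is defined. After one more round trip it arrives with coordinate $\xi'+\lambda$. Unless the value $0$ occurs, this repeats until the coordinate lies in $(0,\lambda)$, and then the particle passes.

Thus a complete stay on one side acts on $(0,\lambda)$ by $\xi\mapsto-\mu_\pm-\xi\pmod\lambda$. A stay on the left followed by one on the right gives
$$\xi\mapsto\xi+\chi\lambda\pmod\lambda .$$
This is an irrational rotation, and for each $y$ only countably many initial values ever lead to $\xi=0$. ∎

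Fix this $\varepsilon$. Next we assemble walls from simpler parts, of the kind that the billiard provides.

**Definition 4.** A *block* is a sequence of at least two open half-planes in which neighbours have nonparallel boundaries. It has *angle* $\omega$ if each outward normal is obtained from the preceding one by a counterclockwise turn through $\omega$. The *mirror* between neighbours $H,H'$ is the reflection exchanging $H$ with $\mathbb C\setminus\overline{H'}$.

A *corridor* is a finite row of blocks, read as one sequence of half-planes. A particle sits in one of them, $H$, with position $z\in H$, and heads for a neighbour $H'$:

- if $z\in H'$, it moves to $H'$, keeping its position and direction;
- if $z\notin\overline{H'}$ and $H,H'$ belong to the same block, it stays in $H$ and turns back, and its position is reflected in their mirror;
- otherwise its motion is undefined.

**Lemma 3.** *For every large odd $Q$ there is a corridor $\mathcal C$ with these properties.*

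1. *Its blocks have length $2$ or $3$ and angle $\omega=\pi/2+4\pi/Q$. The directions of all mirror axes are multiples of $\pi/(2Q)$.*
2. *Every corridor close enough to $\mathcal C$, with the same directions of mirror axes, reproduces in the disc $|z|<20$ the motion of a perturbation of $\mathcal M_\varepsilon$ small enough for Lemma 2. Intermediate positions stay in a fixed bounded set. Each wall is reproduced by three consecutive blocks, and its faces are products of their mirrors.*

*Proof.* We first use the angle $\pi/2$. Take a wall of $\mathcal M_\varepsilon$ with left face $\sigma_-$ and right face $\sigma_+$. Choose positively oriented orthonormal coordinates in which $E=\{x>0\}$. The axes of $\sigma_\pm$ then make angles less than $1/20$ with the horizontal.

For large $r$, let the middle block be
$$\{y>-r\},\quad\{x<0\},\quad\{y<r\}.$$
Its mirrors are $\rho_-(x,y)=(y+r,x-r)$ and $\rho_+(x,y)=(r-y,r-x)$. On each side of it put a copy of the block
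$$\{y>x-r\},\quad\{y<r-x\},$$
whose mirror has axis $x=r$. Move the left and right copies so that their mirrors become $\rho_\pm\sigma_\pm\rho_\pm$. This takes a rotation through less than $1/20$ about $(r,\pm r)$ and a translation bounded independently of $r$. Before the move, the points $0$ and $(r,\pm r)$ are at distance $r/\sqrt2$ from both boundary lines. So, for large $r$, the move does not change which of these half-planes contain points at bounded distance from them.

Let a particle come from the left with bounded position $z$. It crosses the left block and enters $\{y>-r\}$. If $z\notin\overline E$, it crosses everything else. If $z\in E$, it turns back with position $\rho_-z$, near $(r,-r)$. It enters the second half-plane of the left block and is reflected there to $\rho_-\sigma_-z$. It re-enters $\{y>-r\}$ exactly when $\sigma_-z\in E$. It is then reflected to $\sigma_-z$ and leaves through the left block. The same argument, with $\rho_+$ and $(r,r)$, applies from the right.

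Apart from the conditions on $z$ and $\sigma_\pm z$ relative to $E$, all inequalities used hold with a margin. Hence any three nearby blocks reproduce a nearby wall. Its half-plane is the exterior of the central half-plane, and its faces are $\rho_\pm\rho'_\pm\rho_\pm$, where $\rho'_\pm$ are the side mirrors.

For large $Q$, approximate each middle block by one of angle $\omega$ whose axes have directions in $\frac{\pi}{2Q}\mathbb Z$. This is possible because $\omega$ belongs to this group. If $\rho,\rho'$ have axis directions $\theta,\theta'$, then $\rho\rho'\rho$ has axis direction $2\theta-\theta'$. The faces of $\mathcal M_\varepsilon$ have directions $0$ and $\pi/2$. So the side blocks can be approximated in the same way, keeping the directions of all faces exact. ∎

We now look for corridors among the admissible steps. Fix an odd $Q>24$ and put
$$\beta=\frac\pi4-\frac{2\pi}Q,\qquad g=\tan\beta\in(0,1),\qquad \omega=\pi-2\beta,\qquad v_j=e^{i(j+1/2)\omega}.$$
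Note that
$$(1+ig)v_{j+1}=(-1+ig)v_j. \tag{4}$$
Fix also an integer $k$, a positive multiple $A$ of $4$, and numbers $\nu_0,\dots,\nu_k\in\frac12+\mathbb Z$. Write $b_j=A+2j-1$ and $d_j=\nu_j-\nu_{j-1}$.

**Definition 5.** A positive integer $Y$ is *suitable* if, for $1\le j\le k$, the number $m_j=(4Y+2+d_j)/b_j$ is an integer congruent to $3$ modulo $4$.

Take $n=QY$ with $Y$ large and suitable. Then
$$m_jb_j\varphi=\pi/2-2\beta+(2+d_j)\varphi. \tag{5}$$
Through Lemma 5, the constants in $O(\cdot)$ may depend on all the fixed data, but not on $Y$. Put
$$P_j=R_{\pi/2-b_j\varphi},\quad t_j=\tan\Big(\frac\pi4+\frac{b_j\varphi}2\Big),\quad \varrho_j=t_j\sin\varphi,\quad \eta_j=(A+2j)\varphi .$$
The point $t_j$ is the centre of $P_j$. The formulas for the sum and difference of tangents give
$$t_{j+1}-t_j=(\varrho_j+\varrho_{j+1})/\cos\eta_j. \tag{6}$$

For $0\le j\le k$, let
$$U_j=P_jV\cap P_{j+1}^{-1}V,\qquad o_j=t_j+\varrho_j/\cos\eta_j+ig\varphi .$$
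By (1) and (6), within distance $O(\varphi^2)$ of $o_j$ the set $U_j$ coincides with the wedge of half-angle $\eta_j$ that opens vertically upwards from the point $\operatorname{Re}o_j$. The right side of this wedge bounds the half-plane
$$K_j=\{\langle z-t_j,e^{-i\eta_j}\rangle<\varrho_j\}=\{\langle z-t_{j+1},e^{-i\eta_j}\rangle<-\varrho_{j+1}\}. \tag{7}$$

**Lemma 4.** *Let $1\le j\le k$ and $m\in\{m_j,m_j\pm2\}$. Suppose that $z\in U_{j-1}$ with $z=o_{j-1}+O(\varphi^2)$, or that $z\in\tau U_j$ with $z=\tau o_j+O(\varphi^2)$. If $P_j^mz\in U_j\cup\tau U_{j-1}$ and $Y$ is large, then $z,P_jz,\dots,P_j^mz$ all lie in $V$.*

*Proof.* Since $\tau P_j\tau=P_j^{-1}$, the hypotheses give $P_jz\in V$ and $P_j^{m-1}z\in V$. Also $z-t_j=\pm\varphi(-1+ig)+O(\varphi^2)$. By (1), the circle about $t_j$ through $z$ lies in $V$ except for two arcs. They are centred at the arguments $\pm(\pi/2+\varphi)$ and have half-width $\delta=\beta+O(\varphi)$.

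Modulo $\pi$, the argument of $P_j^lz-t_j$ is $(l+1)\pi/2+\vartheta_l$, where $\vartheta_l=\vartheta_0-lb_j\varphi$. By (5), $\vartheta_l$ decreases from $\pi/2-\beta+O(\varphi)$ to $\beta+O(\varphi)$. So the condition $P_j^lz\in V$ reads
$$\vartheta_l<\pi/2-\delta\pm\varphi\quad(l\text{ odd}),\qquad \vartheta_l>\delta\pm\varphi\quad(l\text{ even}),$$
with signs depending on $l$. Now $\vartheta_l-\vartheta_{l+2}=2b_j\varphi\ge2\varphi$. Hence the case $l=1$ implies all odd cases, and the case $l=m-1$ implies all even ones. ∎

Let us bring the wedges into one plane and magnify them. Fix $c_0\in\mathbb C$. Let $G_0$ be an orientation-preserving similarity of ratio $1/(A\varphi^2)$, and put
$$G_j=G_{j-1}P_j^{-m_j},\qquad C_j=G_jt_j,\qquad H_j=G_jK_j=\{\langle z,u_j\rangle<h_j\},\quad |u_j|=1 .$$
We specify $G_0$ by requiring $u_0=v_0e^{i\nu_0\varphi}$ and the case $j=0$ of
$$C_j=-\frac{\varrho_0}{A\varphi^2}(1+ig)v_j+c_j .$$
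For $j>0$ this equation defines $c_j$.

**Lemma 5.**

1. *We have $u_j=v_je^{i\nu_j\varphi}$. If $\nu_{j-1}+\nu_j=0$, the mirror between $H_{j-1}$ and $H_j$ has axis direction exactly $j\omega+\pi/2$.*
2. *We have*
$$c_{j+1}-c_j=\frac{4j+2+2i(A+2j+\nu_j)}A\,v_j+O(\varphi),\qquad h_j=\langle c_j,v_j\rangle+\frac{2j-g\nu_j}A+O(\varphi). \tag{8}$$
*On bounded sets, $G_jU_j$ is the intersection of $H_j$ with a second half-plane. As $Y\to\infty$ it tends to a strip of width $2g(1+2j/A)$.*
3. *Regard $H_0,\dots,H_k$ as one block. Represent a particle in $H_j$ with position $z$ by $G_j^{-1}z$ if it heads right, and by $\tau G_j^{-1}z$ if it heads left. Consider a move whose old and new positions lie in a fixed bounded set and in the respective sets $G_jU_j$. For large $Y$, the representing points are joined by admissible steps of the maps $P_1,\dots,P_k$.*

*Proof.* By (5) and $m_j\equiv3\pmod4$, the turn from $u_{j-1}$ to $u_j$ is
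$$-m_j\pi/2+m_jb_j\varphi-2\varphi\equiv\omega+d_j\varphi \pmod{2\pi}.$$
The mirror sends the direction $u_{j-1}$ to $-u_j$. This proves part 1.

Since $C_{j+1}=G_jt_{j+1}$, formulas (6) and (7) give the exact relations
$$C_{j+1}-C_j=\frac{\varrho_j+\varrho_{j+1}}{A\varphi^2}(1+i\tan\eta_j)u_j,\qquad h_j=\langle C_j,u_j\rangle+\frac{\varrho_j}{A\varphi^2}. \tag{9}$$
Insert $\varrho_0=\varphi+O(\varphi^2)$ and $\varrho_j=\varrho_0+2j\varphi^2+O(\varphi^3)$, and use (4). This yields (8). In particular the $c_j$ are bounded, and hence so are the points $G_jo_j$. At $o_j$ the wedge has width $2g\varphi\tan\eta_j$. This proves part 2.

By (7), the map $P_j^2\tau$ sends $K_{j-1}$ onto the exterior of $K_j$. Therefore the mirror between $H_{j-1}$ and $H_j$ is
$$G_jP_j^{m_j+2}\tau G_j^{-1}=G_{j-1}\tau P_j^{m_j-2}G_{j-1}^{-1}.$$
On representing points, a passage between $H_{j-1}$ and $H_j$ in either direction acts as $P_j^{m_j}$. A reflection acts as $P_j^{m_j-2}$ for a particle in $H_{j-1}$, and as $P_j^{m_j+2}$ for a particle in $H_j$. Bounded positions correspond to points within $O(\varphi^2)$ of the points $o_j$ or $\tau o_j$, so Lemma 4 proves part 3. ∎

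It remains to steer the half-planes $H_j$ to prescribed places. Suppose $\nu_j/A\to\kappa_j$. Letting first $Y$ and then $A$ tend to infinity turns (8) into
$$c_{j+1}-c_j=2i(1+\kappa_j)v_j,\qquad h_j=\langle c_j,v_j\rangle-g\kappa_j. \tag{10}$$
Shrink the corridor $\mathcal C$ of Lemma 3 by a homothety, so that the disc $\Omega=\{|z|<g/4\}$ contains all the positions used and meets all the boundary lines. This does not change $\chi$.

**Lemma 6.** *For some $k$, the blocks of $\mathcal C$ can be assigned, in order, to intervals of indices in $\{0,\dots,k\}$, separated by gaps of at least four indices, so that (10) has a solution with real $\kappa_j$ and the following properties.*

1. *On the blocks, $\{\langle z,v_j\rangle<h_j\}$ are the half-planes of $\mathcal C$.*
2. *If $j-1$ and $j$ belong to one block, then $\kappa_{j-1}+\kappa_j=0$.*
3. *In the gaps, $g/2\le h_j\le3g/2$.*

*Proof.* We have $\omega=(Q+8)\pi/(2Q)$ and $\gcd(Q+8,4Q)=1$. Thus $\arg v_j$ runs periodically through all of $\omega/2+\frac\pi{2Q}\mathbb Z$ modulo $2\pi$. By Lemma 3, the normals of each block therefore occur as consecutive vectors $v_j$, arbitrarily far along the sequence. We allow an initial gap before the first block and end with the last block.

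For any real sequence $f_j$, put $\Delta_j=\frac{1+g^2}2(f_{j+1}-2f_j+f_{j-1})$. Substitution, using (4), shows that (10) is solved by
$$c_j=(1+ig)v_j\big(g(f_{j-1}-f_j)+i(f_{j-1}+f_j)\big),$$
$$\kappa_j=-1-2f_j-\Delta_j,\qquad h_j=g(1+\Delta_j).$$

Property 1 prescribes $\Delta_j$ on a block. This determines $f$ on the block and its two adjacent indices, up to an affine function of $j$. Property 2 prescribes one or two consecutive sums $f_{j-1}+f_j$, which can be arranged by the choice of that function. The resulting values can be taken independent of where the block is placed.

Across a gap of length $\ell$ between two blocks, interpolate the two given values at each end by a cubic polynomial. Its second differences are $O(1/\ell)$, so $|\Delta_j|\le1/2$ if the gaps are long. In the initial gap, continue $f$ affinely. ∎

**Lemma 7.** *Fix the data of Lemma 6 and a residue $Y_0$ modulo a positive integer $D$. Put $L=4D\,(2k)!$. For every positive multiple $A$ of $L$ there are half-integers $\nu_j=\kappa_jA+O(1)$, with error bounded independently of $A$, such that:*

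1. *$\nu_{j-1}+\nu_j=0$ whenever $j-1$ and $j$ belong to one block;*
2. *there is an infinite arithmetic progression of suitable $Y\equiv Y_0\pmod D$.*

*Both properties persist if $L$ is added to one $\nu_l$ with $l$ in a gap.*

*Proof.* We shall arrange that, for $1\le j\le k$,
$$d_j\equiv(-1)^{j+1}\pmod4,\qquad d_j\equiv-4Y_0-2\pmod{2j-1}. \tag{11}$$
For a block whose second index is $j$, choose an integer $d=2\kappa_jA+O(1)$ with
$$d\equiv(-1)^{j+1}\ (\mathrm{mod}\ 8),\quad d\equiv-4Y_0-2\ (\mathrm{mod}\ 2j-1),\quad d\equiv4Y_0+2\ (\mathrm{mod}\ 2j+1).$$
Put $\nu_j=d/2$, and give the other indices of the block the value $-d/2$. Then property 1 and (11) hold within the block. Moreover, $\nu_l\equiv(-1)^{l+1}/2\pmod4$ at all its indices $l$.

From the end of one block to the beginning of the next, choose increments $d_j=(\kappa_j-\kappa_{j-1})A+O(1)$ satisfying (11). Their sum differs from the required one by a bounded multiple of $4$. The consecutive moduli $4(2j-1)$ and $4(2j+1)$ have greatest common divisor $4$, so a bounded change of two increments corrects the sum. In the initial gap no correction is needed.

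Now consider the congruences
$$Y\equiv Y_0\pmod D,\qquad 4Y+2+d_j\equiv0\pmod{b_j}\quad(1\le j\le k).$$
The number $b_j$ is odd and divisible by $2j-1$. By (11), the $j$-th congruence reduces to $Y\equiv Y_0\pmod{2j-1}$. Any common divisor of $b_j$ and another modulus divides $A$, and hence divides $2j-1$. So the congruences are pairwise compatible, and their solutions form an infinite progression.

For a solution we have $m_jb_j\equiv2+d_j\equiv3b_j\pmod4$, so $Y$ is suitable. Finally, adding $L$ to $\nu_l$ preserves (11). ∎

*Proof of Theorem 1.* Pass to a subprogression on which $N$ is constant modulo $8$. Then $n/N$ is constant, and $n$ runs through all large members of a residue class modulo some $D$. Choose an odd $Q>24$, coprime to $D$ and large enough for Lemma 3. The numbers $n=QY$ in this class are those with $Y\equiv Y_0\pmod D$, for some $Y_0$.

Apply Lemmas 6 and 7, taking $c_0$ from Lemma 6. In the gap separating the blocks of $W_1$ from those of $W_2$, pick three consecutive indices $p-1,p,p+1$ with $\operatorname{Im}v_p\ne0$. We consider four sequences $\nu$: the one from Lemma 7, and the three obtained by adding $L$ at one of these indices.

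Fix $A$ large. For each of the four sequences and all large $Y$ in its progression, the numbers $h_j$ of (8) are as close as we wish to those of Lemma 6. By Lemma 5:

- in the gaps, $G_jU_j$ contains $\Omega$;
- on the blocks, $G_jU_j\cap\Omega=H_j\cap\Omega$;
- the blocks form a corridor close to $\mathcal C$, with exactly the same directions of mirror axes.

By Lemma 3, this corridor reproduces a rescaled small perturbation of $\mathcal M_\varepsilon$. Particles cross the gaps freely, so by part 3 of Lemma 5 their motion is carried out by admissible steps. We must still make the number $\chi$ of this machine irrational.

By (8), $\chi$ and $\lambda$ have limits $\chi_\infty$ and $\lambda_\infty>0$ as $Y\to\infty$. Adding $L$ to $\nu_l$ translates the limiting half-planes $H_j$, $j>l$, by $w_l=2iLv_l/A$. For our three indices, this translates $W_2,\dots,W_{15}$ and leaves $W_1$ in place. By (3), $\lambda_\infty$ is unchanged and $\chi_\infty$ changes by
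$$\frac{4\operatorname{Re}w_l}{\lambda_\infty}=-\frac{8L}{A\lambda_\infty}\operatorname{Im}v_l .$$
If all four values of $\chi_\infty$ were rational, then so would be
$$\frac{\operatorname{Im}v_{p-1}+\operatorname{Im}v_{p+1}}{\operatorname{Im}v_p}=2\cos\omega=-2\sin\frac{4\pi}Q .$$
But this is an algebraic integer in $(-1,0)$. Hence one of the four sequences has irrational $\chi_\infty$. Fix that sequence and its progression of $Y$.

The number $\chi$ is unchanged by translations and homotheties of the corridor. To compute it we may therefore put $C_0=0$ and omit the factor $1/(A\varphi^2)$ in (9). Then all $u_j$ and $h_j$ are fixed rational functions of $\zeta=e^{i\varphi/2}$ over the number field $\mathbb K=\mathbb Q(i,v_0)$. The same holds for the coefficients of the mirrors and of their products. Thus
$$\chi=\Phi(\zeta)/\Psi(\zeta)$$
for polynomials $\Phi,\Psi$ over $\mathbb K$ that do not depend on $Y$.

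The number $\zeta$ is a primitive root of unity of order $4n$. For large $Y$ its degree over $\mathbb K$ exceeds the degrees of $\Phi$ and $\Psi$. If $\chi$ were then equal to a rational number $q$, we would have $\Phi=q\Psi$ identically, and so $\chi_\infty=q$. This is a contradiction. Hence $\chi$ is irrational for all large $Y$ in the progression.

Lemma 2 now gives an open parallelogram $\Pi$ of positions for a particle heading left from a fixed $H_j$. For almost every $z\in\Pi$, the point $\tau G_j^{-1}z$ starts a sequence of admissible steps through infinitely many different points. These steps have $0<b\le b_k$, a bound independent of $Y$.

By Lemma 1, almost every point of the open parallelogram $S\tau G_j^{-1}\Pi$ has an infinite forward $T'$-orbit, and so is not periodic for $T$. Since periodic points form an open set, this parallelogram contains none. The corresponding values of $N$ form an infinite arithmetic progression inside the given one. ∎
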